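# Conjugacy rigidity of surfaces without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed surface without conjugate points is determined up to isometry, among all closed surfaces, by the smooth conjugacy class of its geodesic flow. This was known for nonpositive curvature and for Anosov flows. The proof recovers the periods of holomorphic 1-forms from fibrewise holomorphic invariant distributions, which we construct without hyperbolicity. As a companion result, we prove the two-dimensional case of the lens rigidity conjecture of Cekić, Guillarmou and Lefeuvre.

## 1. Introduction

All surfaces are connected and all metrics are smooth. A *smooth orbit equivalence* between geodesic flows is a $C^\infty$ diffeomorphism $\phi:SM_1\to SM_2$ with $d\phi(X_1)=\tau X_2$, where $X_i$ are the geodesic vector fields and $\tau$ is a positive function. It is a *conjugacy* if $\tau=1$.

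The conjugacy rigidity problem asks which closed manifolds are determined by their geodesic flows [CK]. Some hypothesis is needed, as Zoll spheres and the examples in [CK] show. The natural candidate is the absence of conjugate points. The best previous results for surfaces are the following.

- Flat tori and Klein bottles are rigid [Cr, CK].
- Surfaces of genus at least 2 and nonpositive curvature are rigid, by Croke [Cr], Otal [Ot] and Croke–Fathi–Feldman [CFF].
- Surfaces with Anosov geodesic flow are rigid, by Guillarmou–Lefeuvre–Paternain [GLP].

There are surfaces without conjugate points in none of these classes, for instance those of [BBB], whose Green bundles are discontinuous. We settle the smooth problem for all surfaces without conjugate points.

**Theorem A.** *Let $(M_1,g_1)$ be a closed surface without conjugate points and let $(M_2,g_2)$ be any closed surface.*

1. *If their geodesic flows are smoothly conjugate, the surfaces are isometric.*
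2. *If $\chi(M_1)<0$ and their geodesic flows are smoothly orbit equivalent, the surfaces are homothetic.*

The key idea comes from [GLP], in the form given by Echevarría Cuesta [EC] for orbit equivalences of thermostats. A holomorphic 1-form is lifted to a closed invariant current whose density has only positive vertical frequencies. A wavefront set argument shows that orbit equivalences preserve such currents, and hence periods. Torelli's theorem, applied on every finite cover, then recovers the conformal structure.

Both papers use the Anosov property to construct the currents and to transport them. Our main new ingredient is the following existence theorem.

**Theorem B.** *Let $M$ be a closed oriented surface of genus at least 2 without conjugate points. For every holomorphic 1-form $\omega$ there is a distribution $u=u_1+u_3+u_5+\cdots\in H^{-1}(SM)$ with $Xu=0$ and $u_1=\omega$.*

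This was proved in negative curvature in [GK] and for Anosov surfaces in [PSU]. The argument of [PSU] needs a coercive lower bound on the index form, whereas we only know that this form is nonnegative. Nonnegativity controls the coexact part of a 1-form, but says nothing directly about its periods. We show that a short flow average of the coexact part is controlled in $H^1$. We then bound the periods using fractal invariant measures that lie in $H^{-1}$.

For surfaces with boundary, the method of [GLP] gives rigidity from *marked* data [EL]. Our last theorem removes the marking. The *lens data* of a surface with strictly convex boundary give the length and the exit vector of each geodesic entering from the boundary. The surface is of *Anosov type* if it also has no conjugate points and its trapped set is hyperbolic.

**Theorem C.** *Let $M_1,M_2$ be compact surfaces with nonempty strictly convex boundary, without conjugate points, and with the same lens data. There is a diffeomorphism $f:M_1\to M_2$, equal to the identity on the boundary, such that $g_1$ and $f^*g_2$ have the same marked boundary distance. If both surfaces are of Anosov type, $f$ can be chosen to be an isometry.*

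The last assertion is Conjecture 1.7 of [CGL] in dimension two. Previously the conformal class was known to be determined [Gu]. The metric was known to be determined for simple discs, negatively curved cylinders, analytic metrics, and pairs of nearby metrics; see [CGL, §1.3].

**Scope.** Theorem A assumes a smooth equivalence. We do not prove marked length spectrum rigidity, which [CFF] and [GLP] obtain in their classes. The proof of Theorem C is independent of Theorem A and uses holomorphic methods only through [EL].

## 2. Preliminaries

In Sections 2–4, $M$ is closed, oriented, of genus at least 2, and has no conjugate points. All geodesics of the universal cover $\widetilde M$ are then minimizing.

Let $\pi:SM\to M$ be the projection, $\varphi_t$ the geodesic flow, $V$ the generator of rotation in the fibres, and $H=[V,X]$. Then $[X,H]=KV$, where $K$ is the curvature. Let $(\alpha,\beta,\psi)$ be the coframe dual to $(X,H,V)$. We have $d\alpha=\psi\wedge\beta$ and $\pi^*dA=\alpha\wedge\beta$. The Liouville form $\mu=-\alpha\wedge d\alpha$ orients $SM$ and does not depend on the orientation of $M$. We write $\|\cdot\|$ for the $L^2$ norm and $(u,w)=\int uw\,\mu$ for the bilinear pairing.

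Every distribution on $SM$ is a sum of modes $u_k$ with $Vu_k=iku_k$. We have $X=\eta_++\eta_-$, where $\eta_\pm$ shifts modes by $\pm1$. Complex 1-forms on $M$ are identified with functions having only the modes $\pm1$. Holomorphic 1-forms are the solutions of $\eta_-\omega=0$ in mode 1. For such an $\omega$ and any 1-form $\sigma$,
$$(\omega,\sigma)=\pi\int_M\sigma\wedge *\omega=-i\pi\int_M\sigma\wedge\omega. \tag{1}$$

Let $Q(y,z)=\int(Xy\,Xz-Kyz)\,\mu$ and $Q(y)=Q(y,\bar y)$. The Pestov identity (see [PSU]) states that, for smooth $w$,
$$\|VXw\|^2-\|Xw\|^2=Q(Vw). \tag{2}$$

We use three known results.

**(F1)** There is a bounded measurable solution $r$ of $Xr+r^2+K=0$ [Ho]. Hence $Q(y)=\|Xy-ry\|^2\ge0$.

**(F2)** The geodesic flow is topologically transitive [Eb]. Hence its continuous first integrals are constant.

**(F3)** Let $J_1,J_2$ be complex structures compatible with the orientation of $M$. Suppose that on every finite cover $M'$ their holomorphic 1-forms span the same subspace of $H^1(M';\mathbb C)$. Then $F^*J_2=J_1$ for a diffeomorphism $F$ isotopic to the identity. This is Torelli's theorem combined with [GLP, Lemma 3.8].

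**Lemma 1.** *If $w$ is smooth and $VXw=0$, then $w$ is constant.*

*Proof.* By (2) and (F1), $-\|Xw\|^2\ge0$. Now apply (F2). ∎

**Lemma 2.** *Let $u$ be a distribution on $SM$.*

1. *If $u_k=0$ for all $k<0$, then $\xi(V)\ge0$ for all $\xi\in\mathrm{WF}(u)$.*
2. *If $\xi(V)>0$ for all $\xi\in\mathrm{WF}(u)$, then $\sum_{k<0}u_k$ is smooth.*

*Proof.* After multiplying by a cutoff on $M$, we may work on $\mathbb R^2\times S^1$ with $V=\partial_\theta$. The directions in which the Fourier transform $\hat u(\xi',k)$ fails to decay rapidly are exactly those occurring in $\mathrm{WF}(u)$; see [Hö, §8.1]. In case 1, $\hat u$ vanishes for $k<0$. In case 2, it decays rapidly on the closed cone $k\le0$. ∎

## 3. Invariant measures in $H^{-1}$

Let $\Gamma=\pi_1(M)$, acting on $\widetilde M$.

**Proposition 3.** *For each $a\in\Gamma\setminus\{1\}$ there is a finite flow-invariant measure $m\in H^{-1}(SM)$ such that $\int\sigma\,dm=\int_a\sigma$ for every closed 1-form $\sigma$ on $M$.*

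*Proof.* Choose a conjugate $b$ of $a$ that does not commute with $a$. The group $\langle a,b\rangle$ is free on $a,b$. Like every finitely generated subgroup of a closed hyperbolic surface group, it is quasi-isometrically embedded in $\Gamma$. Fix $o\in\widetilde M$.

*Construction.* Let $W=s_1\cdots s_n$ be a word with letters in $\{a,b\}$. Extend the sequence $(s_j)$ periodically. Put $p_j=s_1\cdots s_jo$ for $j\ge0$, and extend to all $j$ by $p_{j+n}=Wp_j$. Then $(p_j)$ is a quasi-geodesic with constants independent of $W$.

A closed geodesic $\gamma_W$ in the class of $W$ has a lift satisfying $W\tilde\gamma_W(t)=\tilde\gamma_W(t+L_W)$. The space $\widetilde M$ is Gromov hyperbolic. By the Morse lemma, there are a constant $R$ independent of $W$ and times $t_j$ such that
$$d(\tilde\gamma_W(t_j),p_j)\le R,\qquad t_{j+n}=t_j+L_W.$$
Since $\tilde\gamma_W$ is minimizing, $|t_{j+1}-t_j|\le D$, where $D=2R+\max\{d(o,ao),d(o,bo)\}$. So $L_W\le nD$, and the intervals $I_j=[t_j-D,t_j+D]$, $0\le j<n$, cover a period.

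Define an invariant measure $m_n$ by
$$\int G\,dm_n=\frac1{n2^n}\sum_{|W|=n}\int_0^{L_W}G(\dot\gamma_W(t))\,dt.$$
Its mass is at most $D$. Every $W$ is homologous to $na$, so $\int\sigma\,dm_n=\int_a\sigma$ for closed $\sigma$. Let $m$ be a weak limit of a subsequence.

*Mass of small balls.* Let $B=B(v,\delta)\subset SM$ be a small open ball, and fix a lift $\tilde v$ of $v$. Orbits separate at most exponentially. So for a fixed small $c_0>0$ and $k=\lfloor c_0\log(1/\delta)\rfloor$, every geodesic starting in $B(\tilde v,\delta)$ stays within distance 1 of $\gamma_{\tilde v}$ for $|t|\le(k+1)D$. Let $\mathcal O$ be the set of points of $\Gamma o$ within distance $R+1$ of this segment of $\gamma_{\tilde v}$. Then $\#\mathcal O\le Ck$.

Let $n\ge k$ and fix $j$. Suppose that $\dot\gamma_W(I_j)$ meets $B$. Translating by a deck transformation, we find $h\in\Gamma$ such that both $ho$ and $hs_{j+1}\cdots s_{j+k}o$ lie in $\mathcal O$. This leaves at most $Ck^2$ possibilities for the element $s_{j+1}\cdots s_{j+k}$, and hence for these $k$ letters. So the proportion of words $W$ for which $\dot\gamma_W(I_j)$ meets $B$ is at most $Ck^22^{-k}$.

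During an interval of length $2D$, an orbit spends time at most $C\delta$ in $B$. Therefore $m_n(B)\le C\delta k^22^{-k}$. Passing to the limit, there is $\kappa>0$ with
$$m(B(v,\delta))\le C\delta^{1+\kappa}$$
for all $v$ and $\delta$.

Summing over dyadic scales gives $\iint d(v,v')^{-1}\,dm\,dm<\infty$. On the closed 3-manifold $SM$, the kernel of $(1-\Delta)^{-1}$ is positive and at most $C/d(v,v')$. Hence $m\in H^{-1}(SM)$. ∎

## 4. Proof of Theorem B

Let $P$ be the projection onto the odd modes with $|k|\ge3$. It is bounded on every $H^s(SM)$ and is its own transpose.

**Proposition 4.** *For each holomorphic 1-form $\omega$ there is $C$ such that*
$$|(\omega,Xw)|\le C\|PXw\|_{H^1}\qquad\text{for all }w\in C^\infty(SM).$$

*Proof.* Both sides depend only on the even modes of $w$, so assume $w$ is even. Write
$$Xw=\vartheta+f,\qquad f=PXw,\qquad \varepsilon=\|f\|_{H^1},$$
where $\vartheta$ is a 1-form. Decompose $\vartheta=\sigma+e$, with $\sigma$ closed, $e=*dh$ and $\int h\,dA=0$. Define $q$ by $d\vartheta=de=q\,dA$, so that $q=\Delta h$. The constants below do not depend on $w$.

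*Step 1: an estimate for $q$.* By (2),
$$0\le Q(Vw)=\|Vf\|^2-\|f\|^2\le C\varepsilon^2.$$
The commutation relations give $(X^2+K)Vw=(XV-H)Xw$. For a 1-form, $(XV-H)\vartheta=d(\pi^*\vartheta)(X,H)=q$. Thus
$$q=(X^2+K)Vw-XVf+Hf.$$
Pairing with a smooth function $y$ gives
$$(q,y)=-Q(Vw,y)+(Vf,Xy)+(Hf,y).$$
By the Cauchy–Schwarz inequality for the nonnegative form $Q$,
$$|(q,y)|\le C\varepsilon\,(\|y\|+\|Xy\|)\qquad\text{for all }y\in C^\infty(SM). \tag{3}$$
Taking $y=\bar h$ and using the Poincaré inequality on $M$, we obtain
$$\|e\|\le C\varepsilon. \tag{4}$$

*Step 2: averaging gains a derivative.* Fix $\zeta\in C_c^\infty(\mathbb R)$ with integral 1, and put
$$\hat e=\int\zeta(t)\,e\circ\varphi_t\,dt\in C^\infty(SM).$$
As a function, $e=\iota_X\pi^*e$. Also $\iota_X\pi^*de=q\beta$. Cartan's formula and integration by parts give
$$d\hat e=-\int\zeta'(t)\,\varphi_t^*\pi^*e\,dt-\Theta,\qquad \Theta=\int\zeta(t)\,\varphi_t^*(q\beta)\,dt.$$
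By (4), the first term has $L^2$ norm at most $C\varepsilon$.

To estimate $\Theta$, let $Z$ be a smooth complex vector field on $SM$. Put $\hat Z=\int\zeta(t)(\varphi_t)_*Z\,dt$ and $y=\beta(\hat Z)$. Invariance of $\mu$ gives $\int\Theta(Z)\,\mu=(q,y)$. Moreover,
$$Xy=(\mathcal L_X\beta)(\hat Z)+\beta([X,\hat Z]),\qquad [X,\hat Z]=\int\zeta'(t)(\varphi_t)_*Z\,dt.$$
Hence $\|y\|+\|Xy\|\le C\|Z\|$, and (3) yields $\|\Theta\|\le C\varepsilon$. We conclude that
$$\|\hat e\|_{H^1}\le C\varepsilon. \tag{5}$$

*Step 3: the periods.* Let $a$ belong to a fixed finite generating set of $\Gamma$, and let $m$ be the measure of Proposition 3. By invariance of $m$,
$$0=\int Xw\,dm=\int_a\sigma+\int\hat e\,dm+\int f\,dm.$$
Since $m\in H^{-1}$, (5) gives $|\int_a\sigma|\le C\varepsilon$. So the cohomology class of $\sigma$ has norm at most $C\varepsilon$. The coexact form $e$ is orthogonal to harmonic forms, so by (1),
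$$|(\omega,Xw)|=\pi\Big|\int_M\sigma\wedge\omega\Big|\le C\varepsilon. \qquad ∎$$

*Proof of Theorem B.* By Proposition 4, the functional $PXw\mapsto-(\omega,Xw)$ is well defined and bounded for the $H^1$ norm. By Hahn–Banach it is represented by some $U\in H^{-1}$. Then $(\omega+PU,Xw)=0$ for all smooth $w$, so $X(\omega+PU)=0$.

Let $u$ be the sum of the positive modes of $\omega+PU$. Its modes are odd and $u_1=\omega$. For $k\ge2$ we have $(Xu)_k=(X(\omega+PU))_k=0$. The only other possible mode is $(Xu)_0=\eta_-\omega=0$. ∎

## 5. Orbit equivalences preserve the twist cone

In this section $g_1,g_2$ are metrics on one closed oriented surface $M$ of genus at least 2, and $g_1$ has no conjugate points. We fix a smooth orbit equivalence $\phi:S_1M\to S_2M$, with $d\phi(X_1)=\tau X_2$. Let $A_i$ be the area of $g_i$.

**Lemma 5.** *There is a constant $c>0$ such that*
$$\phi^*d\alpha_2=c\,d\alpha_1,\qquad \int\tau\,\mu_1=2\pi cA_1,\qquad A_2=c^2A_1. \tag{6}$$
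*Moreover, $\phi$ preserves orientation.*

*Proof.* The forms $\phi^*d\alpha_2$ and $d\alpha_1$ are both annihilated by $X_1$, so $\phi^*d\alpha_2=c\,d\alpha_1$ for a function $c$. Both are closed, so $X_1c=0$, and $c$ is constant by (F2).

The form $\phi^*\alpha_2-c\alpha_1$ is closed, so its wedge product with $d\alpha_1$ integrates to zero. This gives the second identity, and hence $c>0$. Finally, $\phi^*\mu_2=c\tau\mu_1$, which gives the remaining assertions. ∎

For either metric, let $N=T(SM)/\mathbb RX$. An orbit of the linearized flow on $N$ has the form $\dot yV+yH$, where $\ddot y+Ky=0$. We thus identify $N_v$ with the space of real solutions of the Jacobi equation along $\gamma_v$. The map $d\phi:N_1\to N_2$ intertwines the linearized flows up to the time change.

The next lemma is due to Croke [Cr] for conjugacies.

**Lemma 6.** *The metric $g_2$ has no conjugate points.*

*Proof.* For a nonzero solution $y$, the argument of $\dot y+iy$ crosses $\pi\mathbb Z$ exactly at the zeros of $y$, and always upwards. So its increment over a compact interval differs by at most $\pi$ from $\pi$ times the number of zeros.

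In the frames $(V_i,H_i)$, the map $d\phi:N_1\to N_2$ has determinant $c>0$. Let $\varrho:S_1M\to\mathbb R/2\pi\mathbb Z$ be the angle of the rotation in its polar decomposition. A positive symmetric matrix turns each vector by less than $\pi/2$, and nonzero solutions for $g_1$ have at most one zero. Hence, if $\ell$ is an orbit segment for $g_1$ and a nonzero solution along $\phi(\ell)$ has $n$ zeros, then
$$\Big|\pi n-\int_\ell d\varrho\Big|\le4\pi. \tag{7}$$

Apply (7) to the iterates of a closed orbit. It follows that $d\varrho$ has nonnegative integral on every closed orbit. Since $\chi(M)\ne0$, the Gysin sequence shows that $[d\varrho]$ is pulled back from $H^1(M;\mathbb R)$. Every nontrivial free homotopy class contains a closed geodesic, and so does its inverse. Therefore $[d\varrho]=0$, and (7) bounds $n$ uniformly.

Suppose that $g_2$ has conjugate points. Then there are $T>0$ and a nonempty open set $\mathcal U\subset S_2M$ such that every geodesic starting in $\mathcal U$ has a conjugate pair in $[0,T]$. By Sturm's theorem, every solution along such a geodesic vanishes in $[0,T]$. By Poincaré recurrence, some orbit visits $\mathcal U$ at arbitrarily large times. This contradicts the bound on $n$. ∎

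For either metric, let $V_t\in N_v$ be the solution with $y(t)=0$ and $\dot y(t)=1$. Equivalently, $V_t=d\varphi_{-t}V(\varphi_tv)$. Define the *twist cone*
$$\mathcal C=\{sV_t:\ v\in SM,\ s>0,\ t\in\mathbb R\}\subset N.$$
It consists of the solutions that cross zero upwards. It is open and connected. It is disjoint from $-\mathcal C$ because there are no conjugate points. Reversing the orientation of $M$ exchanges $\mathcal C$ and $-\mathcal C$.

**Lemma 7.** *Either $d\phi(\mathcal C_1)=\mathcal C_2$ or $d\phi(\mathcal C_1)=-\mathcal C_2$.*

*Proof.* The path $t\mapsto\mathbb RV_t$ in the projective line of $N_v$ is injective. Since $[X,V]=-H$, we have $d\alpha(V_t,\partial_tV_t)=-1$. So this path traces an open arc, in the direction that is negative for $d\alpha$. Its limits $E^\pm(v)$ as $t\to\pm\infty$ are the Green lines. If they coincide, the arc is the complement of one point. In all cases the arc is determined by $E^-$, $E^+$ and the direction.

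We claim that a nonzero $Y\in N_v$ satisfies
$$Y\in E^+(v)\iff\int_0^\infty|d\varphi_tY|^{-2}\,dt=\infty. \tag{8}$$
Let $y$ be the corresponding solution. It has no zero on some half-line $[t_0,\infty)$. Choose a solution $z$ with $y\dot z-\dot yz=1$. The line $\mathbb RV_t$ is spanned by the solution $z-\frac{z(t)}{y(t)}\,y$, and $(z/y)'=y^{-2}$. Thus $Y\in E^+(v)$ if and only if $\int_{t_0}^\infty y^{-2}=\infty$.

The function $r=\dot y/y$ solves $\dot r+r^2+K=0$ on all of $[t_0,\infty)$. As $K$ is bounded, Riccati comparison shows that $r$ is bounded there. So $|d\varphi_tY|^2=y^2+\dot y^2$ is comparable to $y^2$, which proves (8).

Condition (8) is preserved by $d\phi$, since $\tau^{\pm1}$ and $d\phi^{\pm1}$ are bounded. So $d\phi(E_1^+)=E_2^+$, and likewise $d\phi(E_1^-)=E_2^-$. Since $c>0$, the direction is also preserved. Hence $d\phi(\mathcal C_1\cup-\mathcal C_1)=\mathcal C_2\cup-\mathcal C_2$, and the lemma follows by connectedness. ∎

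This argument requires neither continuity nor transversality of the Green lines. The next observation is due to Bohr, Lefeuvre and Paternain [BLP].

**Lemma 8.** *Suppose that $Xu=0$ and $u_k=0$ for $k<0$. Then every $\xi\in\mathrm{WF}(u)$ annihilates $X$ and is strictly positive on the corresponding fibre of $\mathcal C$.*

*Proof.* Elliptic regularity gives $\xi(X)=0$. The wavefront set is flow-invariant, so Lemma 2 gives $j(t):=\xi(V_t)\ge0$ for all $t$.

A nonzero linear functional on $N_v$ is the Wronskian with a nonzero solution. Evaluating on $V_t$ shows that this solution is $j$. A nonzero solution changes sign at each zero, so $j>0$. ∎

## 6. Proof of Theorem A

Keep the setting of Section 5, and let $J_i$ be the complex structure of $g_i$.

**Proposition 9.** *Suppose that $\pi_2\circ\phi$ is homotopic to $\pi_1$, where $\pi_i:S_iM\to M$ are the projections. Then the holomorphic 1-forms of $J_1$ and of $J_2$ span the same subspace of $H^1(M;\mathbb C)$.*

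*Proof.* Let $o_1$ be the given orientation. By Lemma 7, we can choose an orientation $o_2$ for $(M,g_2)$ such that $d\phi(\mathcal C_1)=\mathcal C_2$. We use $o_2$ to define modes on $S_2M$, and show at the end that $o_2=o_1$.

Let $\omega$ be holomorphic for $J_1$, let $u$ be given by Theorem B, and put $u'=u\circ\phi^{-1}$. Then $X_2u'=0$. Since $V_2\in\mathcal C_2=d\phi(\mathcal C_1)$, Lemma 8 shows that $\xi(V_2)>0$ on $\mathrm{WF}(u')$. By Lemma 2, the sum of the negative modes of $u'$ is smooth. So is its odd part
$$w=u'_{-1}+u'_{-3}+\cdots.$$
The equation $X_2u'=0$ gives $X_2w=\eta_+u'_{-1}$, which lies in mode 0. By Lemmas 6 and 1, $w$ is constant, hence zero. Thus $u'_{-1}=0$, and mode 0 of $X_2u'=0$ reads $\eta_-u'_1=0$. Therefore $\omega'=u'_1$ is a holomorphic 1-form for $(g_2,o_2)$.

Let $\sigma$ be a closed 1-form on $M$. The form $\phi^*\pi_2^*\sigma-\pi_1^*\sigma$ is exact, and the current $u\,d\alpha_1$ is closed because $X_1u=0$. By Lemma 5,
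$$\int u'\,\pi_2^*\sigma\wedge d\alpha_2=c\int u\,\phi^*\pi_2^*\sigma\wedge d\alpha_1=c\int u\,\pi_1^*\sigma\wedge d\alpha_1.$$
For either metric, $\pi^*\sigma\wedge d\alpha=-\sigma\mu$, with $\sigma$ viewed as a function on the right. So (1) gives
$$\int_{(M,o_2)}\sigma\wedge\omega'=c\int_{(M,o_1)}\sigma\wedge\omega.$$
By Poincaré duality, $[\omega']=\pm c[\omega]$. The two spaces of holomorphic classes have the same dimension, so they coincide.

For a nonzero class $[\omega]$ in this common space, $i\int\omega\wedge\bar\omega$ is positive for both $o_1$ and $o_2$. Hence $o_1=o_2$. ∎

*Proof of Theorem A.* A closed surface without conjugate points has $\chi\le0$. If $\chi(M_1)=0$, then $M_1$ is a flat torus or Klein bottle [Ho], so it has a parallel vector field. Closed manifolds with a parallel vector field are conjugacy rigid [CK]. From now on, assume $\chi(M_1)<0$ and let $\phi$ be a smooth orbit equivalence.

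*Reduction to one surface.* The fundamental group of $SM_i$ is an extension of that of $M_i$ by the cyclic group generated by the fibre. It is solvable exactly when $\chi(M_i)\ge0$, so $\chi(M_2)<0$.

Hyperbolic surface groups have no nontrivial normal cyclic subgroup. So $\phi$ preserves the fibre subgroups and induces an isomorphism of the surface groups. By the Dehn–Nielsen theorem, this isomorphism is induced by a diffeomorphism. Use it to identify $M_1$ and $M_2$ with one surface $M$. Since $M$ is aspherical, $\pi_2\circ\phi$ is now homotopic to $\pi_1$.

*The conformal class.* Suppose first that $M$ is orientable. Lifting the homotopy, we see that $\phi$ lifts to every finite cover, and that the lift satisfies the hypothesis of Proposition 9. By (F3), after pulling back $g_2$ by a diffeomorphism isotopic to the identity, we have $g_2=\rho^2g_1$ for a smooth function $\rho>0$.

*The conformal factor.* We use Katok's argument [Ka]. On the universal cover, the lift of $\phi$ moves base points a bounded distance. By Lemma 6, $g_2$-geodesics there are minimizing. Compare the $g_2$-length of a $g_1$-geodesic segment with that of its image under $\phi$. This gives
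$$\int_0^T\tau(\varphi^1_tv)\,dt\le\int_0^T\rho(\gamma_v(t))\,dt+C,$$
with $C$ independent of $v$ and $T$. Integrate against $\mu_1$, divide by $T$, and let $T\to\infty$. By (6) and Cauchy–Schwarz,
$$cA_1\le\int_M\rho\,dA_1\le\sqrt{A_1A_2}=cA_1.$$
Equality forces $\rho\equiv c$. If $\phi$ is a conjugacy, then $c=1$ by (6).

*Non-orientable surfaces.* Apply the above on the orientation cover, with deck involution $\iota$. We obtain $F$ isotopic to the identity with $F^*g_2=c^2g_1$. The map $F^{-1}\iota F\iota$ is a $g_1$-isometry homotopic to the identity. In genus at least 2, such an isometry is the identity. So $F$ descends to $M$. ∎

## 7. Proof of Theorem C

The boundaries of $M_1$ and $M_2$ are identified isometrically. Inward unit vectors are identified through their tangential components, and so are outward ones. Equality of lens data includes equality of the sets of directions of infinite length. The *marked boundary distance* is the distance function on the boundary of the universal cover.

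### 7.1. Geometry of the universal cover

Let $M$ be either surface. Any two points of $\widetilde M$ are joined by a unique geodesic. It is minimizing and depends continuously on its endpoints, and its interior avoids the boundary; see [GM, §2]. The deck group is free, and $\widetilde M$ is quasi-isometric to a tree.

**Lemma 10.** *There is $C_0$ such that every connected subset of a metric sphere in $\widetilde M$ has diameter at most $C_0$.*

*Proof.* Cut $M$ into a disc along disjoint arcs. Their lifts, which we call walls, each separate $\widetilde M$. They cut it into tiles of diameter at most some $D$.

Let $A$ be a connected subset of the sphere of radius $T$ about $x$, and let $p,q\in A$. We may assume $T>4D$. Among the walls separating $x$ from $p$, consecutive ones lie in a common tile. So one of them has distance from $x$ between $T-3D$ and $T-2D$. This wall misses $A$, so it also separates $x$ from $q$. The segments $[x,p]$ and $[x,q]$ meet it within $3D$ of $p$ and $q$ respectively. Hence $d(p,q)\le7D$. ∎

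Fix $x\in\partial\widetilde M$ and parametrize the inward directions at $x$ by $\theta\in[0,\pi]$. Let $\ell(\theta)\in[0,\infty]$ be the length of the geodesic in direction $\theta$, and let $z(\theta)$ be its endpoint when $\ell(\theta)<\infty$. By strict convexity, $\ell$ is continuous, and $z(0)=z(\pi)=x$. When $\ell(\theta)$ and $\ell(\theta')$ are finite,
$$0\le d(z(\theta),z(\theta'))-\Big(\ell(\theta)+\ell(\theta')-2\min_{[\theta,\theta']}\ell\Big)\le C_0. \tag{9}$$

To see this, let $T$ be the minimum, and assume $T>0$, since otherwise one endpoint is $x$. The points at distance $T$ in the directions $[\theta,\theta']$ form a connected subset of a sphere. Lemma 10 then gives the upper bound. The segment $[z(\theta),z(\theta')]$ meets every geodesic from $x$ with direction in $[\theta,\theta']$, including one of length $T$. So it passes within $T$ of $x$, which gives the lower bound.

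Write $(z|z')_p=\frac12\big(d(p,z)+d(p,z')-d(z,z')\big)$ and $B_z(p,q)=d(p,z)-d(q,z)$. For sequences in $\partial\widetilde M$, write $z_n\sim z'_n$ if $(z_n|z'_n)_p\to\infty$. This does not depend on $p$.

**Lemma 11.** *If $z_n\sim z'_n$, then $B_{z_n}-B_{z'_n}\to0$ pointwise.*

*Proof.* It suffices to show that, at each interior point $p$, the angle between the directions to $z_n$ and $z'_n$ tends to zero. The lemma then follows by integrating gradients along paths and using the Lipschitz bound at the boundary.

The segment $[z_n,z'_n]$ has distance at least $(z_n|z'_n)_p$ from $p$. If the angle does not tend to zero, there is therefore a nontrivial arc $I$ of directions at $p$ whose geodesics are infinite. By Lemma 10, the sector that they sweep out up to time $T$ lies within $C_0$ of one segment of length $T$. So its area is $O(T)$.

This area equals $\int_I\int_0^Ty_\theta(t)\,dt\,d\theta$, where $y_\theta$ is the Jacobi solution with $y_\theta(0)=0$ and $\dot y_\theta(0)=1$. A solution $j$ vanishing at a small negative time can be taken positive on $[0,\infty)$. Since $(j/y_\theta)'=-j(0)y_\theta^{-2}$, we get $\int_1^\infty y_\theta^{-2}<\infty$. Jensen's inequality on $[T/2,T]$ then gives $T^{-1}\int_0^Ty_\theta\to\infty$. By Fatou's lemma, this contradicts the area bound. ∎

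### 7.2. Recovering the marking

Let $\Gamma_i$ be the deck groups. Suppose that $x\in\partial\widetilde M_1$ and $x'\in\partial\widetilde M_2$ project to the same boundary point. Matching directions at $x$ and $x'$ defines a continuous bijection
$$\Phi_{x,x'}:\partial\widetilde M_1\to\partial\widetilde M_2,\qquad z_1(\theta)\mapsto z_2(\theta).$$
Equality of lens data gives the following properties.

- (a) $\Phi_{x,x'}$ covers the identity of the boundary, and $d_2(x',\Phi_{x,x'}z)=d_1(x,z)$.
- (b) If $\Phi_{x,x'}(y)=y'$, then $\Phi_{y,y'}(x)=x'$. This follows by reversing the geodesics.
- (c) $\Phi_{ax,bx'}=b\,\Phi_{x,x'}\,a^{-1}$ for $a\in\Gamma_1$ and $b\in\Gamma_2$.
- (d) $\Phi_{x,x'}$ changes all distances by at most a constant $C_0$ independent of $x,x'$. This follows from (9).

**Proposition 12.** *If $y'=\Phi_{x,x'}(y)$, then $\Phi_{y,y'}=\Phi_{x,x'}$.*

*Proof.* Put $\Phi=\Phi_{x,x'}$. By (a), $\Phi_{y,y'}(z)=h(z)\Phi(z)$ for a locally constant map $h:\partial\widetilde M_1\to\Gamma_2$. By (b), $h(x)=1$.

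By (b) and (c), the map $\Phi_{z,\Phi(z)}$ sends $x$ to $x'$ and $y$ to $h(z)^{-1}y'$. So (d) gives $d_2(x',h(z)^{-1}y')\le d_1(x,y)+C_0$. Thus $h$ takes finitely many values. Property (a) also gives
$$B_{\Phi(z)}\big(h(z)^{-1}y',x'\big)=B_z(y,x). \tag{10}$$

*Claim: if $z_n\sim z'_n$, $h(z_n)=h_1$ and $h(z'_n)=h_2$ for all $n$, then $h_1=h_2$.*

Put $w_n=\Phi(z_n)$, $w'_n=\Phi(z'_n)$ and $b=h_1^{-1}h_2$. Applying (d) to $\Phi$ and to $\Phi_{y,y'}$ gives $w_n\sim w'_n$ and $w_n\sim bw'_n$. Pass to a subsequence along which $B_{w_n}$ converges to a function $B$. By Lemma 11, $B_{w'_n}$ and $B_{bw'_n}$ also converge to $B$. Hence $B(bp,bq)=B(p,q)$ for all $p,q$.

By (10) and Lemma 11 in $\widetilde M_1$, we have $B(h_1^{-1}y',x')=B(h_2^{-1}y',x')$. With $p=h_2^{-1}y'$, this says that $B(bp,p)=0$. Therefore $B(b^kp,p)=0$ for all $k\in\mathbb Z$.

Apply the four-point inequality of the Gromov hyperbolic space $\widetilde M_2$ to $w_n,p,b^kp,b^{-k}p$, and let $n\to\infty$. This gives
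$$d_2(p,b^{2k}p)\le d_2(p,b^kp)+C.$$
So $b$ has stable translation length zero. As $\Gamma_2$ is free and acts properly and cocompactly, $b=1$. This proves the claim.

Now consider $\theta\mapsto h(z_1(\theta))$, which is locally constant on $\{\ell<\infty\}$. Let $I$ be a component of the closed set $\{\ell=\infty\}$. If directions $\theta_n,\theta'_n$ of finite length both approach $I$, then $\min_{[\theta_n,\theta'_n]}\ell\to\infty$. By (9), $z_1(\theta_n)\sim z_1(\theta'_n)$. Since $h$ has finite range, the claim shows that $h\circ z_1$ takes a single value near $I$.

So $h\circ z_1$ extends to a locally constant function on $[0,\pi]$. It equals 1 at $\theta=0$, hence everywhere. ∎

*Proof of Theorem C.* By Proposition 12 and (a), $\Phi$ preserves distances. For $a\in\Gamma_1$, define $a'\in\Gamma_2$ by $\Phi(ax)=a'x'$. Proposition 12 and (c) give $\Phi\circ a=a'\circ\Phi$. Thus $a\mapsto a'$ is an isomorphism and $\Phi$ is equivariant.

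Since $\widetilde M_2$ is contractible, $\Phi$ extends equivariantly to $\widetilde M_1$. This yields a homotopy equivalence $M_1\to M_2$ that is the identity on the boundary. By Nielsen's theorem [He, Theorem 13.1], it is homotopic relative to the boundary to a diffeomorphism $f$; for discs this is immediate. A lift of $f$ restricts to $\Phi$, so $g_1$ and $f^*g_2$ have the same marked boundary distance.

Erchenko and Lefeuvre [EL, Theorem 1.1] proved that two metrics of Anosov type on a compact oriented surface with the same marked boundary distance are isometric by a diffeomorphism fixing the boundary. This finishes the orientable case. Otherwise, apply their theorem on the orientation cover. An isometry is determined by its restriction to the boundary, so the resulting isometry commutes with the deck involution and descends. ∎

## References

[BBB] W. Ballmann, M. Brin, K. Burns, *On surfaces with no conjugate points*, J. Differential Geom. 25 (1987).

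[BLP] J. Bohr, T. Lefeuvre, G. P. Paternain, *Invariant distributions and the transport twistor space of closed surfaces*, arXiv:2301.07391.

[CGL] M. Cekić, C. Guillarmou, T. Lefeuvre, *Local lens rigidity for manifolds of Anosov type*, Anal. PDE 17 (2024).

[Cr] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).

[CFF] C. Croke, A. Fathi, J. Feldman, *The marked length-spectrum of a surface of nonpositive curvature*, Topology 31 (1992).

[CK] C. Croke, B. Kleiner, *Conjugacy and rigidity for manifolds with a parallel vector field*, J. Differential Geom. 39 (1994).

[Eb] P. Eberlein, *Geodesic flow in certain manifolds without conjugate points*, Trans. Amer. Math. Soc. 167 (1972).

[EC] J. Echevarría Cuesta, *Smooth orbit equivalence rigidity for dissipative geodesic flows*, arXiv:2406.00607.

[EL] A. Erchenko, T. Lefeuvre, *Marked boundary rigidity for surfaces of Anosov type*, arXiv:2305.06893.

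[Gu] C. Guillarmou, *Lens rigidity for manifolds with hyperbolic trapped sets*, J. Amer. Math. Soc. 30 (2017).

[GLP] C. Guillarmou, T. Lefeuvre, G. P. Paternain, *Marked length spectrum rigidity for Anosov surfaces*, Duke Math. J. 174 (2025).

[GM] C. Guillarmou, M. Mazzucchelli, *Marked boundary rigidity for surfaces*, Ergodic Theory Dynam. Systems 38 (2018).

[GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).

[He] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86, Princeton, 1976.

[Ho] E. Hopf, *Closed surfaces without conjugate points*, Proc. Nat. Acad. Sci. USA 34 (1948).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer.

[Ka] A. Katok, *Four applications of conformal equivalence to geometry and dynamics*, Ergodic Theory Dynam. Systems 8* (1988).

[Ot] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).

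[PSU] G. P. Paternain, M. Salo, G. Uhlmann, *Spectral rigidity and invariant distributions on Anosov surfaces*, J. Differential Geom. 98 (2014).
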